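\documentclass[reqno,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[breaklinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\td}{\,\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\nb}{\overline{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\arsinh}{arsinh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}

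\begin{document}

\title[Periods along geodesic hypersurfaces]{Subconvexity and a Weyl law in short intervals for periods of automorphic forms along geodesic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a fixed automorphic form on a hyperbolic manifold of dimension $n\geq3$ and its periods against the Laplace eigenfunctions of a compact totally geodesic hypersurface. We prove an asymptotic formula for the mean square of the periods of the form and of its normal derivative in every spectral interval $[T,T+H]$ with $T^{\frac13+\frac{2}{3n}+\eps}\leq H\leq T$. This gives a subconvex bound for these Gross--Prasad periods in all dimensions, with a saving which tends to the Weyl saving $T^{2/3}$ as $n\to\infty$. The manifold need not be arithmetic.
\end{abstract}

\maketitle

\section*{Introduction}

The periods of an automorphic form against the eigenfunctions of a geodesic cycle decay exponentially. For hyperbolic manifolds, J.~M\"ollers and B.~{\O}rsted~\cite{MO} isolated the exponential factor and bounded the remaining factor on average. Their estimate is the analogue for periods of the convexity bound for $L$-functions, and they asked how it is connected with subconvexity. In this paper we break their bound in the Gross--Prasad case, that of a hypersurface, in every dimension $n\geq3$. The proof draws on three subjects:
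\begin{enumerate}[(1)]
\item (Spectral theory) The detection of a short spectral interval by Gaussian beams,
\item (Fourier analysis) Decoupling for a system of quadratic forms attached to the conformal group,
\item (Incidence geometry) The number of flats which are rich in a separated set.
\end{enumerate}
Under (1) the problem becomes one of equidistribution for very thin tubes, tested against very oscillatory functions. Topics (2) and (3) provide estimates for the functions and for the tubes in a pair of dual $L^p$-spaces.

\subsection{Geodesic hypersurfaces and Cauchy data}

Let $Y$ be a connected complete hyperbolic manifold of finite volume and dimension $n\geq3$, and put $d=n-1$. We fix a bounded non-constant Laplace eigenfunction $\phi$ on $Y$, for instance a cusp form, or any non-constant eigenfunction if $Y$ is compact. Its eigenvalue has the form $\frac{d^2}{4}-\nu^2$ with $\nu\in i\RR\cup(0,\frac d2)$.

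Let $Y'$ be a compact connected totally geodesic hypersurface of $Y$, possibly immersed, with a unit normal field $\partial_r$. Choose an orthonormal basis $(\phi_j)_j$ of $L^2(Y')$ of Laplace eigenfunctions with eigenvalues $\lambda_j$. The Cauchy data of $\phi$ along $Y'$ are encoded in the periods
\begin{equation*}
 c_j=\int_{Y'}\phi\cdot\overline{\phi_j},\qquad c_j'=\int_{Y'}\partial_r\phi\cdot\overline{\phi_j}.
\end{equation*}
In this setting \cite[Theorem A]{MO} states that
\begin{equation}
 \sum_{\sqrt{\lambda_j}\leq T}|c_j|^2e^{\pi\sqrt{\lambda_j}}\ll T^{n-2}.\label{eq:MO}
\end{equation}

\subsection{Asymptotics of periods}

For $\lambda_j>0$ put
\begin{equation*}
 b_j=\big(|c_j|^2+\lambda_j^{-1}|c_j'|^2\big)e^{\pi\sqrt{\lambda_j}}.
\end{equation*}
Both periods are needed for a universal formula, since all $c_j$ vanish if $\phi$ is odd under a reflection in $Y'$. Define
\begin{equation*}
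 \theta_n=\frac13+\frac{2}{3n},\qquad C=\frac{2\pi}{J}\,\frac{\vol(Y')}{\vol(Y)}\,\|\phi\|_{L^2(Y)}^2,
\end{equation*}
where $J=2^{d-3}\Gamma(\frac d2)^2\Gamma(\frac d2+\nu)\Gamma(\frac d2-\nu)/\Gamma(d)>0$.

\begin{thmalph}\label{thm:A}
For every $\eps>0$ there is $\delta>0$ such that for $T^{\theta_n+\eps}\leq H\leq T$ and $T\to\infty$:
\begin{equation*}
 \sum_{T\leq\sqrt{\lambda_j}<T+H}b_j=\big(C+O(T^{-\delta})\big)\int_T^{T+H}t^{n-3}\td t.
\end{equation*}
In particular,
\begin{equation}
 |c_j|^2e^{\pi\sqrt{\lambda_j}}\ll_\eps\big(\sqrt{\lambda_j}\big)^{n-2-\frac{2(n-1)}{3n}+\eps}.\label{eq:Subconvex}
\end{equation}
\end{thmalph}

The implied constants depend on $Y$, $Y'$ and $\phi$, but the exponent $\theta_n$ depends only on the dimension. Since $C>0$, each of these intervals contains a non-zero period once $T$ is large. The bound \eqref{eq:Subconvex} extends to one-sided hypersurfaces by passing to a double cover of $Y'$.

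\subsection{Relation to other results}

The proof of \eqref{eq:MO} follows the method of Bernstein--Reznikov~\cite{BR04}, and M\"ollers--Su~\cite{MS} extended it to all spaces of rank one. For $n\geq3$ we know of no published improvement of the individual bound which \eqref{eq:MO} implies.

On hyperbolic surfaces, intervals of length $T^{2/3}=T^{\theta_2}$ were reached by Good~\cite{Goo81} for Fourier coefficients at a cusp, and by Reznikov~\cite{Rez08} for spherical Fourier coefficients. Both use identities of Rankin--Selberg type. In higher dimensions this approach was applied to coefficients at a cusp by Sarnak~\cite{Sar94} and Kr\"otz--Stanton~\cite{KS04}.

For triple products on surfaces, Bernstein--Reznikov~\cite{BR10} saved a factor $T^{1/3}$ over their mean value bound. The Weyl saving $T^{2/3}$ was obtained by Blomer--Jana--Nelson~\cite{BJN23} for the modular group, and by Adve et al.~\cite{ABK} for two fixed holomorphic forms on any cocompact lattice. The saving in \eqref{eq:Subconvex} is $T^{4/9}$ for $n=3$ and $T^{1/2}$ for $n=4$, and it increases to $T^{2/3}$.

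The periods $c_j$ are those in the conjectures of Gross--Prasad~\cite{GP92} and Ichino--Ikeda~\cite{II10}. For $n=3$ and arithmetic data, Ichino's formula~\cite{Ich08} expresses $\sqrt{\lambda_j}|c_j|^2e^{\pi\sqrt{\lambda_j}}$ through the central value of a twisted triple product $L$-function, up to adjoint $L$-values and local factors. For this quantity \eqref{eq:Subconvex} lowers the exponent of $\sqrt{\lambda_j}$ from the convexity value $2$ to $\frac{14}{9}$.

The principle of bounding periods by equidistribution is due to Venkatesh~\cite{Ven10}. Microlocalized test vectors were used by Nelson--Venkatesh~\cite{NV21} to compute long averages of Gross--Prasad periods, and by Nelson~\cite{Nel23} to prove subconvexity for unitary groups by amplification. These two works impose a stability condition on the large parameters. It fails in our situation for $n\geq4$, because only one parameter grows.

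\subsection{Strategy of proof}

Write $Y=\Gamma\backslash\HH^n$, $G=\Isom(\HH^n)$ and $X=\Gamma\backslash G$. On the hypersurface at distance about $\log T$ from $Y'$, the periods with $\sqrt{\lambda_j}\approx T$ appear without their exponential factor. An interval of length $T/L$ can be detected there by integrating $\phi$ against a \emph{beam}, a wave packet of length $L$, width $L^{1/2}$ and frequency one. Moving the beam by $g\in G$ gives a function $F_{V_L}$ on $X$. We need the mean square of this function over a translate of the frame bundle of $Y'$.

The function $F_{V_L}$ changes little across a thin \emph{tube} around this submanifold. The tube has two short sides $\eta_1=L^{-1}$ and $\eta_2R=TL^{-2}$, and $d-1$ long sides $R=TL^{-3/2}$. Let $\mu$ be the probability density on $X$ obtained by projecting it. The precise definitions are given in Sections~\ref{sec:Beams} and \ref{sec:Tubes}. We prove:

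\begin{thmalph}\label{thm:B}
\begin{enumerate}[(1)]
\item Let $p=\frac{2n}{n-2}$. For every bounded set $\calA\subseteq C_c^\infty(\HH^n)$ and $\eps>0$:
\begin{equation*}
 \Big\|\sup_{V\in\calA}|F_{V_L}|\Big\|_{L^p(X)}\ll L^\eps,\qquad L\geq1.
\end{equation*}
\item For every $\eps>0$ there is $\delta>0$ such that for $R\geq2$, $0<\eta_1,\eta_2\leq R^{-\eps}$ and $\eta_1\eta_2R^d\geq R^\eps$:
\begin{equation*}
 \big\|\mu-\vol(X)^{-1}\big\|_{L^{n/2}(X)}\ll R^{-\delta}.
\end{equation*}
\end{enumerate}
\end{thmalph}

The exponents $\frac p2$ and $\frac n2$ are dual, so the two estimates can be combined by H\"older's inequality. The tube has volume comparable to $\eta_1\eta_2R^d=T^dL^{-3n/2}$. This equals one at $T/L=T^{\theta_n}$, which explains the exponent. We deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B} in Section~\ref{sec:Spectral}, and prove the two parts of Theorem~\ref{thm:B} in Sections~\ref{sec:Decoupling} and \ref{sec:Incidence}.

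\subsection{Concluding remarks}

Part (1) rests on the decoupling theory of Bourgain--Demeter~\cite{BD15}, in the form proved for systems of quadratic forms by Guo--Oh--Zhang--Zorin-Kranich~\cite{GOZZ23}. Part (2) uses the idea, found in Solymosi--T\'oth~\cite{ST06}, of counting rich flats through the small simplices they contain. The spectral gap of $Y$ affects only $\delta$.

A tube whose volume tends to zero cannot equidistribute, so $\theta_n$ is the limit of our argument. We do not reach the Weyl exponent $\frac13$ for any fixed $n$. Cycles of higher codimension are not treated, and we do not analyze the local factors in Ichino's formula. All results proved here concern the periods themselves.

\section{Hyperbolic geometry - beams and tubes}

We set up coordinates adapted to $Y'$ and define the objects in Theorem~\ref{thm:B}.

\subsection{Coordinates on the group $G$}

We use the upper half-space $\HH^n=\{z=(x,y):x\in\RR^d,\,y>0\}$ with its invariant measure $\td z=y^{-n}\td x\td y$, and write $x=(x_1,x')\in\RR\times\RR^{d-1}$. Let $\BB$ be the open unit ball in the boundary $\RR^d$, and $\Sigma=\{|z|=1\}$ the hemisphere over it. The stabilizer $G'$ of $\BB$ in $G$ is the isometry group of $\Sigma$. It is also the isometry group of the Poincar\'e metric $|\mathrm{d}x|/P(x)$ on $\BB$, where $P(x)=\frac12(1-|x|^2)$. After a conjugation, $Y'=\Gamma'\backslash\Sigma$ with $\Gamma'\subseteq\Gamma\cap G'$, and $\partial_r$ points towards $\BB$. Put $X'=\Gamma'\backslash G'$.

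For $t>0$ and $\xi\in\RR^d$ define elements of $G$ by
\begin{equation}
 a_tz=tz,\qquad \nb_\xi z=\frac{z+|z|^2\xi}{1+2\xi\cdot x+|\xi|^2|z|^2}.\label{eq:AN}
\end{equation}
The map $\xi\mapsto\nb_\xi$ is a homomorphism, and $\nb_\xi a_t=a_t\nb_{t\xi}$. The stabilizer of the boundary point $0$ is $O(d)\{a_t\}\{\nb_\xi\}$ in $G$ and $O(d)$ in $G'$. Hence every $g\in G$ with $g(0)\in\BB$ has a unique decomposition
\begin{equation*}
 g=ha_t\nb_\xi,\qquad h\in G'.
\end{equation*}
We describe $h$ by the point $\zeta=h(0)\in\BB$ and the matrix $O\in O(d)$ with $Dh(0)=2P(\zeta)O$. The Haar measure $\td h$ is a multiple of $P(\zeta)^{-d}\td\zeta\td O$, and we normalize it to give $X'$ mass one. A Haar measure on $G$ is then given in these coordinates by $\td g=t^{-d-1}\td h\td t\td\xi$.

If $\Omega\subseteq G$ is compact, then at most $\#(\Gamma\cap\Omega\Omega^{-1})$ points of an orbit $\Gamma g$ lie in any right translate of $\Omega$. This gives:

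\begin{lemma}\label{lem:Separation}
Restrict $h$ and $t$ to fixed compact sets and $\xi$ to any ball of radius one. Then for every $g\in G$ there are $O(1)$ elements $\gamma\in\Gamma$ for which $\gamma g$ has the form $ha_t\nb_\xi$.
\end{lemma}

\subsection{Distortion of the Poincar\'e metric}

For $g\in G$ and $x,gx\in\BB$ put
\begin{equation*}
 u_g(x)=\log\frac{P(gx)}{|Dg(x)|P(x)},
\end{equation*}
where $|Dg|$ is the conformal factor. This is a cocycle which vanishes for $g\in G'$. From \eqref{eq:AN} we compute
\begin{equation}
 u_{a_t\nb_\xi}(x)=\log\frac{1+2\xi\cdot x+(|\xi|^2-t^2)|x|^2}{t(1-|x|^2)}.\label{eq:u}
\end{equation}
Suppose $\gamma\zeta\in\BB$ and $\gamma h=\tilde ha_{t_0}\nb_{\xi_0}$. Then $u_\gamma\circ h=u_{a_{t_0}\nb_{\xi_0}}$. Comparing values and gradients at $0$ determines $t_0$ and $\xi_0$. We obtain $\gamma ha_t\nb_\xi=\tilde ha_{\tilde t}\nb_{\tilde\xi}$ with
\begin{equation}
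 \tilde h(0)=\gamma\zeta,\qquad\tilde t=te^{-u_\gamma(\zeta)},\qquad\tilde\xi=\xi+tP(\zeta)O^{-1}\nabla u_\gamma(\zeta).\label{eq:Cocycle}
\end{equation}

Fix $f_0\in C_c^\infty(\BB)$ with $f_0\geq0$ and $\sum_{\gamma\in\Gamma'}f_0\circ\gamma=1$, and let $\BB_0=\supp f_0$. With $o=(0,1)\in\HH^n$ define for $\gamma\in\Gamma$
\begin{equation*}
 \varrho_\gamma=e^{\frac12\dist(o,\gamma o)},\qquad E_\gamma=\{\zeta\in\BB_0:\gamma\zeta\in\BB_0,\ |u_\gamma(\zeta)|\leq2\}.
\end{equation*}

\begin{lemma}\label{lem:Local}
There is $c_0>0$ with the following properties.
\begin{enumerate}[(1)]
\item On $E_\gamma$ we have $1+|\nabla u_\gamma|\asymp\varrho_\gamma$. For $x$ within distance $c_0/\varrho_\gamma$ of $E_\gamma$, the points $x$ and $\gamma x$ lie in a fixed compact subset of $\BB$, and $|\partial^\alpha u_\gamma(x)|\ll_\alpha\varrho_\gamma^{|\alpha|}$ for every multi-index $\alpha$.
\item Let $\varrho\geq1$. A ball of radius at most $c_0/(4\varrho)$ meets $E_\gamma$ for $O(\varrho^d)$ elements $\gamma$ with $\varrho_\gamma\leq2\varrho$.
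\end{enumerate}
\end{lemma}

\begin{proof}
Take $h\in G'$ with $h(0)\in E_\gamma$ and write $\gamma=\tilde ha_t\nb_\xi h^{-1}$. Here $h$, $\tilde h$ and $t$ lie in fixed compact sets. Since $2\cosh\dist(o,\nb_\xi o)=2+|\xi|^2$ we have $\varrho_\gamma\asymp1+|\xi|$. Now (1) follows from \eqref{eq:AN}, \eqref{eq:u} and \eqref{eq:Cocycle}.

For (2) take $h$ with $h(0)$ the centre of the ball. By (1) and \eqref{eq:Cocycle}, each $\gamma$ in question satisfies $\gamma h=\tilde ha_t\nb_\xi$ with $\tilde h,t$ in fixed compact sets and $|\xi|\ll\varrho$. Apply Lemma~\ref{lem:Separation}.
\end{proof}

\subsection{Beams}\label{sec:Beams}

For $v\in C_c^\infty(\HH^n)$ define a function on $X$ by
\begin{equation*}
 F_v(g)=\int_{\HH^n}\phi(gz)v(z)e^{ix_1}\td z.
\end{equation*}
A change of variables shows that for $g_0\in G$
\begin{equation}
 F_v(gg_0^{-1})=F_{v^{g_0}}(g),\qquad v^{g_0}(z)=v(g_0z)e^{i((g_0z)_1-x_1)}.\label{eq:Translate}
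\end{equation}
In particular $F_v$ and $F_{v^{g_0}}$ have the same $L^p$-norms. The \emph{beam} of length $L\geq1$ with profile $V\in C_c^\infty(\HH^n)$ is given by the amplitude
\begin{equation*}
 V_L(x,y)=L^{-n/4}V(L^{-1}x_1,L^{-1/2}x',y).
\end{equation*}
We refer to $(L^{-1}x_1,L^{-1/2}x',y)$ as the scaled coordinates. A set of profiles is bounded if its elements have a common compact support and each derivative is uniformly bounded. We write $V+O(\epsilon)$ for a profile $V+\epsilon W$ with $W$ in a fixed bounded set.

\begin{lemma}\label{lem:Stable}
Let $V$ vary in a bounded set and let $\epsilon>0$ be small. If $g_0=a_t\nb_\xi$ with $|\log t|\ll\epsilon L^{-1}$, $|\xi_1|\ll\epsilon L^{-2}$ and $|\xi|\ll\epsilon L^{-3/2}$, then $(V_L)^{g_0}=(V+O(\epsilon))_L$.
\end{lemma}

\begin{proof}
On compact sets in the scaled coordinates, the denominator in \eqref{eq:AN} is $1+O(\epsilon/L)$, while $|z|^2\xi_1=O(\epsilon)$ and $|z|^2\xi'=O(\epsilon L^{1/2})$. These bounds persist under differentiation in the scaled coordinates. So $g_0$ and $g_0^{-1}$ differ from the identity by $O(\epsilon)$ in these coordinates, and $(g_0z)_1-x_1=O(\epsilon)$, with all derivatives.
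\end{proof}

\subsection{Tubes}\label{sec:Tubes}

Fix an even function $\vartheta\in C_c^\infty(-1,1)$ with $\vartheta\geq0$ and integral one, and put $\vartheta_\eta(s)=\eta^{-1}\vartheta(s/\eta)$. For $0<\eta_1,\eta_2\leq1\leq R$ define
\begin{equation*}
 \Theta(ha_t\nb_\xi)=f_0(\zeta)\,t^d\,\vartheta_{\eta_1}(\log t)\,\Xi(\xi),\qquad\Xi(\xi)=\vartheta_{\eta_2R}(\xi_1)\prod_{i=2}^d\vartheta_R(\xi_i),
\end{equation*}
and extend $\Theta$ by zero to $G$. It is a probability density, under which $\Gamma'h$ is uniformly distributed in $X'$. Put
\begin{equation*}
 \mu(g)=\sum_{\gamma\in\Gamma}\Theta(\gamma g),\qquad N=\eta_1\eta_2R^d.
\end{equation*}
We have $\Theta\ll N^{-1}$, and $\Theta$ is supported in the \emph{tube}
\begin{equation*}
 U=\{ha_t\nb_\xi:\zeta\in\BB_0,\ |\log t|\leq\eta_1,\ |\xi_1|\leq\eta_2R,\ \xi\in[-R,R]^d\}.
\end{equation*}

\section{Spectral theory - from periods to beams}\label{sec:Spectral}

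In this section we assume Theorem~\ref{thm:B} and deduce Theorem~\ref{thm:A}. By subdividing the interval we may suppose that $\eps$ is small and $H\asymp T^{\theta_n+\eps}$. Put
\begin{equation*}
 L=T^{1-\theta_n-\eps/2},\qquad L_1=T^{1-\theta_n-\eps/4},\qquad H_0=T^{\theta_n+3\eps/4}.
\end{equation*}
The letter $\delta$ denotes a positive number, independent of $T$, which may change from line to line. Note that $L^{3/2}/T$, $L/L_1$, $H_0/H$ and $H/T$ are all $O(T^{-\delta})$. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. We write $\lambda_j=\rho'^2+t_j^2$ with $\rho'=\frac{d-1}{2}$ and $t_j\in[0,\infty)\cup i\RR$.

\subsection{Removing the exponential factor}

Use Fermi coordinates $(q,r)$ about $\Sigma$, where $r$ is the signed distance from $\Sigma$ and $(q,\sqrt{1-|q|^2})\in\Sigma$ is the nearest point. Thus $q$ is a coordinate in the Klein model of $\Sigma$, the volume element of $\Sigma$ is $(1-|q|^2)^{-n/2}\td q$, and
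\begin{equation}
 q=\frac{2x}{1+|z|^2},\qquad\sinh r=\frac{1-|z|^2}{2y}.\label{eq:Fermi}
\end{equation}
Fix $\chi_0\in C_c^\infty(0,\infty)$ with $\int y^{d/2}K_\nu(y)\chi_0(y)\td y=1$. For $\tau=T+O(H)$ define a bounded function on $Y'$ by
\begin{equation*}
 \psi_\tau(q)=\int_0^\infty\phi\big(q,\arsinh(\tau/y)\big)\chi_0(y)\td y.
\end{equation*}

\begin{lemma}\label{lem:ODE}
For $t_j=T+O(H)$ we have
\begin{equation*}
 T^{\rho'}\langle\psi_\tau,\phi_j\rangle=\frac{e^{\pi t_j/2}}{\sqrt{2\pi}}\Big(c_j+\frac{c_j'}{t_j}\Big)+O\big(T^{-\delta}b_j^{1/2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Put $t=t_j$ and $\sinh r=\cot\alpha$. The hyperbolic metric becomes $(\mathrm{d}\alpha^2+g_\Sigma)/\sin^2\alpha$. Write $\langle\phi(\cdot,r),\phi_j\rangle=(\sin\alpha)^{\rho'}f(t\alpha)$. The eigenvalue equation for $\phi$ turns into
\begin{equation*}
 f''(s)=\Big(1+\frac{\nu^2-\frac14}{t^2\sin^2(s/t)}\Big)f(s),\qquad f(s_0)=c_j,\quad f'(s_0)=-\frac{c_j'}{t},
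\end{equation*}
where $s_0=\pi t/2$. On an interval $[c,s_0]$ with $c>0$ fixed, the coefficient is $1+(\nu^2-\frac14)s^{-2}+O(t^{-2})$. Its difference from $1$ has bounded $L^1$-norm. By Gronwall's inequality, the solution operator from $s'$ to $s$ therefore has norm $O(e^{|s-s'|})$.

Without the term $O(t^{-2})$, the equation is solved by $e^{s_0}\sqrt{2s/\pi}K_\nu(s)$ and $e^{-s_0}\sqrt{2\pi s}I_\nu(s)$. By \eqref{eq:BesselAsymptotics} their Cauchy data at $s_0$ are $(1,-1)$ and $(1,1)$, up to $O(t^{-1})$. The interval has length $O(t)$, so Duhamel's formula gives for $s\asymp1$
\begin{equation*}
 e^{-s_0}f(s)=\frac12\Big(c_j+\frac{c_j'}{t}\Big)\sqrt{\frac{2s}{\pi}}K_\nu(s)+O\Big(\frac{|c_j|+|c_j'|/t}{t}\Big).
\end{equation*}
For $\sinh r=\tau/y$, both $t\alpha$ and $T\sin\alpha$ equal $y+O(T^{-\delta})$. It remains to integrate against $\chi_0$.
\end{proof}

\subsection{Beams on the hypersurface}

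Write $\widehat\chi(\xi)=\int\chi(s)e^{-is\cdot\xi}\td s$, and fix $\chi\in C_c^\infty(\RR^d)$ with $\int|\widehat\chi|^2=\vol(S^{d-1})$. Define a measure on $\Sigma$ by
\begin{equation*}
 \td w_\tau(q)=\tau^dL^{-n/4}\chi(L^{-1}\tau q_1,L^{-1/2}\tau q')e^{i\tau q_1}\td q.
\end{equation*}
Let $\varphi'_t(q,\tilde q)$ be the spherical function of $\Sigma$ with eigenvalue $\rho'^2+t^2$. The mean value property gives
\begin{equation*}
 \int_{X'}\phi_j(hq)\overline{\phi_k(h\tilde q)}\td h=\frac{\langle\phi_j,\phi_k\rangle}{\vol(Y')}\varphi'_{t_j}(q,\tilde q).
\end{equation*}
Consequently
\begin{equation}
 \int_{X'}\Big|\int_\Sigma\psi_\tau(hq)\td w_\tau(q)\Big|^2\td h=\frac{1}{\vol(Y')}\sum_j|\langle\psi_\tau,\phi_j\rangle|^2m_\tau(t_j),\label{eq:Parseval}
\end{equation}
where $m_\tau(t)=\iint\varphi'_t(q,\tilde q)\td w_\tau(q)\td\overline{w_\tau}(\tilde q)$.

\begin{lemma}\label{lem:Window}
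The weight $m_\tau(t_j)$ is negligible, uniformly in $j$, unless $t_j$ is real and $|t_j-\tau|\leq H_0$. For real $t$ we have $m_\tau(t)\geq0$, and for $t=T+O(H)$
\begin{equation*}
 \int_{|\tau-t|\leq H_0}m_\tau(t)\td\tau=T\big(1+O(T^{-\delta})\big).
\end{equation*}
\end{lemma}

\begin{proof}
Substitute $q=\tau^{-1}(Ls_1,L^{1/2}s')$, so that $\td w_\tau=L^{n/4}\chi(s)e^{iLs_1}\td s$. For the finitely many imaginary $t_j$ the claim follows by partial integration in $s_1$. For $t\geq0$, formula \eqref{eq:SphericalKlein} gives
\begin{equation*}
 m_\tau(t)=L^{n/2}\int_{S^{d-1}}|I(t,\omega)|^2\td\omega,\qquad I(t,\omega)=\int\chi(s)e^{iLs_1}\calP(q,\omega)^{\rho'-it}\td s.
\end{equation*}
We have $\log\calP(q,\omega)=q\cdot\omega-\frac12|q\wedge\omega|^2+O(|q|^3)$. The linear part of the phase in $I$ is thus $-s\cdot\xi$, where $\xi$ is defined by
\begin{equation}
 \frac t\tau\,\omega=e_1+(L^{-1}\xi_1,L^{-1/2}\xi').\label{eq:xi}
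\end{equation}
On the support of $\chi$ we have $|q|\ll L/T$ and $|q\wedge\omega|\ll(L|\omega'|+L^{1/2})/T$. So the rest of the phase, and each of its derivatives in $s$, is
\begin{equation*}
 \ll\frac tT\Big(\frac{L^2|\omega'|^2}{T}+\frac LT+\frac{L^3}{T^2}\Big)\ll\frac{L^{3/2}}{T}(1+|\xi|).
\end{equation*}
Also $\calP^{\rho'}=1+O(L/T)$ with all derivatives. Interpolate linearly between the linear phase and the full phase. For $|\xi|\geq1$ all intermediate phases have gradient $\gg|\xi|$, and partial integration yields
\begin{equation*}
 I(t,\omega)=\widehat\chi(\xi)+O_k\big(T^{-\delta}(1+|\xi|)^{-k}\big)\qquad\text{for all }k.
\end{equation*}
By \eqref{eq:xi} we have $L|t/\tau-1|\ll1+|\xi|^2$. Hence $|t-\tau|>H_0$ forces $|\xi|\gg T^{\eps/8}$, which proves the first claim. For the last claim use \eqref{eq:xi} to change variables from $(\tau,\omega)$ to $\xi$. In the range of integration, $\td\xi=(1+O(T^{-\delta}))T^{-1}L^{n/2}\vol(S^{d-1})\td\tau\td\omega$.
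\end{proof}

\subsection{The mean square of a beam}

\begin{proposition}\label{prop:MeanSquare}
Uniformly for $\tau=T+O(H)$,
\begin{equation*}
 \sum_j|\langle\psi_\tau,\phi_j\rangle|^2m_\tau(t_j)=\frac{C}{2\pi}+O(T^{-\delta}).
\end{equation*}
\end{proposition}

\begin{proof}
Put $a=a_{1/(2\tau)}$. By \eqref{eq:Fermi} the Fermi coordinates of $az$ satisfy
\begin{equation*}
 \tau q=\frac{x}{1+|z|^2/(4\tau^2)},\qquad\frac{\tau}{\sinh r}=\frac{y}{1-|z|^2/(4\tau^2)}.
\end{equation*}
On compact sets in the scaled coordinates, the map $(x,y)\mapsto(\tau q,\tau/\sinh r)$ differs from the identity by $O(L^2/T^2)$, and $\tau q_1-x_1=O(L^3/T^2)$, with all derivatives. Changing variables, we find
\begin{equation*}
 \int_\Sigma\psi_\tau(hq)\td w_\tau(q)=F_v(ha),\qquad v=\big(V+O(T^{-\delta})\big)_L,
\end{equation*}
with the fixed profile $V(s,y)=\chi(s)\chi_0(y)y^n$.

Consider the tube with $\eta_1=L_1^{-1}$, $\eta_2=L_1^{-1/2}$ and $R=TL_1^{-3/2}=T^{1/n+3\eps/8}$. It has $N=T^{3n\eps/8}$, so Theorem~\ref{thm:B}~(2) applies. For $g=ha_t\nb_\xi\in U$ we have $ga=hag_0$ with $g_0=a_t\nb_{\xi/(2\tau)}$. Lemma~\ref{lem:Stable} applies to $g_0$ with $\epsilon=L/L_1$, and \eqref{eq:Translate} gives
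\begin{equation*}
 F_v(ha)=F_{v^{g_0}}(ga)=F_{V_L}(ga)+O\big(T^{-\delta}F^*(ga)\big).
\end{equation*}
Here $F^*=\sup_{W\in\calA}|F_{W_L}|$ for a fixed bounded set $\calA$ containing $V$. Take squared absolute values and integrate against $\Theta(g)\td g$:
\begin{equation*}
 \int_{X'}|F_v(ha)|^2\td h=\int_X\Big(|F_{V_L}(ga)|^2+O\big(T^{-\delta}F^*(ga)^2\big)\Big)\mu(g)\td g.
\end{equation*}
By H\"older's inequality with the exponents $\frac p2$ and $\frac n2$, and both parts of Theorem~\ref{thm:B}, the right hand side is $\vol(X)^{-1}\|F_{V_L}\|_2^2+O(T^{-\delta})$.

Finally, the mean value property on $Y$ and \eqref{eq:SphericalBessel} show that $\vol(X)^{-1}\|F_{V_L}\|_2^2$ equals
\begin{equation*}
 \frac{\|\phi\|_2^2}{J\vol(Y)}\int_{\RR^d}\frac{|\widehat\chi(\xi)|^2}{\vol(S^{d-1})}\Big|\int y^{d/2}K_\nu\big(|e_1+(L^{-1}\xi_1,L^{-1/2}\xi')|\,y\big)\chi_0(y)\td y\Big|^2\td\xi.
\end{equation*}
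The function $\widehat\chi$ decays rapidly, and the singularity of $K_\nu(|\cdot|)^2$ is integrable on $\RR^d$. By our normalizations the outer integral is therefore $1+O(L^{-1/2})$. Now apply \eqref{eq:Parseval}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

Since $\psi_\tau$ is bounded, Lemma~\ref{lem:Window} allows us to restrict the sum in Proposition~\ref{prop:MeanSquare} to $|t_j-\tau|\leq H_0$. We then insert Lemma~\ref{lem:ODE}. The same argument applies with the normal field reversed, which replaces $c_j'$ by $-c_j'$. Adding the two formulas and using the parallelogram identity, we get
\begin{equation*}
 \sum_{|t_j-\tau|\leq H_0}b_jm_\tau(t_j)=\big(C+O(T^{-\delta})\big)T^{d-1}.
\end{equation*}
All terms are non-negative, and $t_j=\sqrt{\lambda_j}+O(T^{-1})$. Integrate over $\tau\in[T-2H_0,T+H+2H_0]$ for an upper bound, and over $\tau\in[T+2H_0,T+H-2H_0]$ for a lower bound. By Lemma~\ref{lem:Window} this gives
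\begin{equation*}
 \sum_{T\leq\sqrt{\lambda_j}<T+H}b_j=\big(C+O(T^{-\delta})\big)T^{n-3}H,
\end{equation*}
which is the asymptotic formula. Keeping a single term gives \eqref{eq:Subconvex}.\qed

\section{Decoupling - $L^p$-bounds for beams}\label{sec:Decoupling}

We now prove Theorem~\ref{thm:B}~(1). Throughout, $p=\frac{2n}{n-2}$ and $\|\cdot\|_p$ is the norm of $L^p(X)$. For $\ell\geq1$ put
\begin{equation*}
 \|v\|_{k,\ell}^2=\sum_{|\alpha|+j\leq k}\big\|\ell^{|\alpha|}\partial_x^\alpha\partial_y^jv\big\|_{L^2(\HH^n)}^2.
\end{equation*}
Let $\calS(\sigma,e)$ be the following statement. There is $k$ such that, for every $C_1>1$,
\begin{equation*}
 \|F_v\|_p\ll_{C_1}\ell^e\|v\|_{k,\ell}
\end{equation*}
holds for all $\ell\geq1$ and all $v$ supported in a set $\{|x-x_0|\leq C_1\ell^\sigma,\ C_1^{-1}\leq y\leq C_1\}$. By \eqref{eq:Translate} the centre $x_0$ plays no role. The trivial bound $|F_v|\leq\|\phi\|_\infty\|v\|_{L^1}$ gives $\calS(\sigma,d\sigma/2)$. We show that the exponent need not grow with $\sigma$.

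\begin{proposition}\label{prop:Lp}
The statement $\calS(\sigma,d)$ holds for every $\sigma\geq1$.
\end{proposition}

\subsection{A system of quadratic forms}

The special conformal transformations act on the phase $x_1$ through the $d$ quadratic forms
\begin{equation*}
 Q(x)=|x|^2e_1-2x_1x.
\end{equation*}
For $u=(\alpha,\beta)\in\RR^d\times\RR^d$ let $Ef(u)=\int f(x)e^{i(\alpha\cdot x+\beta\cdot Q(x))}\td x$. Fix a Schwartz function $W$ on $\RR^{2d}$ with $|W|\geq1$ on the unit ball and with Fourier support in a small ball around $0$.

\begin{lemma}\label{lem:Decoupling}
Let $A\geq1$ and $f=\sum_\Box f_\Box$, where $f_\Box$ is supported in $\Box$, and $\Box$ runs over the cubes of side $2/A$ centred at the points of $A^{-1}\ZZ^d$ in a fixed bounded set. Then for every $\eps>0$
\begin{equation*}
 \|W(u)Ef(A^2u)\|_{L^p(\mathrm{d}u)}\ll A^\eps\Big(\sum_\Box\|W(u)Ef_\Box(A^2u)\|_{L^p(\mathrm{d}u)}^2\Big)^{1/2}.
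\end{equation*}
\end{lemma}

\begin{proof}
The function $W(A^{-2}u)Ef_\Box(u)$ has Fourier support in the $A^{-2}$-neighbourhood of the graph of $Q$ over $\Box$. By \cite[Theorem 1.1]{GOZZ23} with $q=2$, the inequality therefore holds with $A^{\Gamma_0+\eps}$ in place of $A^\eps$, where
\begin{equation*}
 \Gamma_0=\max_{0\leq d',n'\leq d}\Big((d'-\mathfrak d_{d',n'})\Big(\frac12-\frac1p\Big)-\frac{2(d-n')}{p}\Big).
\end{equation*}
Here $\mathfrak d_{d',n'}$ is the least number of variables, after a linear change of coordinates, on which the forms $\beta\cdot Q(x)$ depend when $\beta$ ranges over a subspace of dimension $n'$ and $x$ over a subspace of dimension $d'$. Thus $r=d'-\mathfrak d_{d',n'}$ is the dimension of the common radical of such restricted forms. For our $p$, the term in the maximum equals
\begin{equation*}
 \frac{r-(d-1)(d-n')}{n}.
\end{equation*}
If $n'=d$ then $r=0$, because $|Q(x)|=|x|^2$. If $n'<d$ and $r\leq d-1$, the term is not positive. If $r=d$ then $n'=0$, because the components of $Q$ are linearly independent, and the term is not positive since $d\geq2$. Hence $\Gamma_0=0$.
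\end{proof}

\subsection{Modulations and isometries}

Let $\sigma\geq\frac98$, let $\ell$ be large, and put $r=\ell^\sigma$ and $A=\ell^{1/8}$. For $u=(\alpha,\beta)$ define
\begin{equation*}
 M_uv(z)=v(z)e^{i(\alpha\cdot x/r+\beta\cdot Q(x/r))}.
\end{equation*}
The next lemma says that such a modulation can almost be undone by an isometry.

\begin{lemma}\label{lem:Modulation}
Let $|u|\leq A^3$, and let $v$ be supported in $\{|x|\leq C_1r,\ C_1^{-1}\leq y\leq C_1\}$. Then there is $\tilde v\in C_c^\infty(\HH^n)$ with $\|F_{\tilde v}\|_p=\|F_{M_uv}\|_p$ and, for all $k$,
\begin{equation*}
 \|\tilde v\|_{k,\ell}\ll\|v\|_{k,\ell},\qquad\|\tilde v-v\|_{k,\ell}\ll\ell^{-1/4}\|v\|_{k+1,\ell}.
\end{equation*}
In the variables $(x/\ell,y)$, the support of $\tilde v$ lies within distance $O(\ell^{-1/4})$ of the support of $v$.
\end{lemma}

\begin{proof}
The vector field
\begin{equation*}
 Z(z)=\alpha_1z+\big((\alpha'\cdot x')e_1-x_1\alpha'\big)+\big(|z|^2\beta-2(\beta\cdot x)z\big)
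\end{equation*}
is the sum of an infinitesimal dilation, rotation and special conformal transformation. So it is a Killing field of $\HH^n$. Its first component is $\alpha\cdot x+\beta\cdot Q(x)+\beta_1y^2$. Let $g_0=a_r\exp(-Z/r)a_r^{-1}$, where $\exp$ denotes the flow at time one. Since $Z$ is polynomial with coefficients $O(A^3)$, Taylor's formula gives for $|z|\ll r$
\begin{equation*}
 g_0z=z-Z(z/r)+O(A^6/r).
\end{equation*}
Moreover $g_0$ multiplies the height $y$ by its Euclidean conformal factor, which is $1+O(A^3/r)$. Both error terms are smooth functions of $z/r$ whose derivatives satisfy the same bounds.

Put $\tilde v=(M_uv)^{g_0}$. The equality of norms follows from \eqref{eq:Translate}. We have $\tilde v(z)=v(g_0z)e^{i\Phi(z)}$, and the terms of first order in $\Phi$ cancel except for one:
\begin{equation*}
 \Phi(z)=-\beta_1y^2/r^2+O(A^6/r).
\end{equation*}
Now pass to the variables $(x/\ell,y)$, with $y\asymp1$. There $\Phi=O(\ell^{-3/8})$, and $g_0^{\pm1}$ differs from the identity by $O(\ell^{-5/8})$, with all derivatives. The remaining claims follow from the chain rule and the fundamental theorem of calculus along the flow.
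\end{proof}

\subsection{Proof of Proposition~\ref{prop:Lp}}

We claim that for $\sigma\geq\frac98$, $e,e'\geq0$ and $\eps>0$
\begin{equation}
 \calS(\sigma-\tfrac18,e')\ \text{ and }\ \calS(\sigma,e)\quad\Longrightarrow\quad\calS\big(\sigma,\max(e'+\eps,e-\tfrac14)\big).\label{eq:Step}
\end{equation}
Let $k$ be admissible in both hypotheses. We may assume that $\ell$ is large and $x_0=0$. Apply $\calS(\sigma,e)$ to the difference $\tilde v-v$ from Lemma~\ref{lem:Modulation}. For $|u|\leq1$ this gives
\begin{equation}
 \|F_v\|_p\leq\|F_{M_{A^2u}v}\|_p+O\big(\ell^{e-1/4}\|v\|_{k+1,\ell}\big).\label{eq:Insert}
\end{equation}
For fixed $g$ we have $F_{M_uv}(g)=Ef(u)$ with
\begin{equation*}
 f(x)=r^de^{irx_1}\int\phi\big(g(rx,y)\big)v(rx,y)y^{-n}\td y.
\end{equation*}
Write $v=\sum v_\Box$ using a smooth partition of unity in $x$ at the scale $r/A=\ell^{\sigma-1/8}$. This scale is at least $\ell$, so $\sum\|v_\Box\|_{k,\ell}^2\ll\|v\|_{k,\ell}^2$. Apply Lemma~\ref{lem:Decoupling} for each $g$, take $L^p$-norms over $X$, and use Minkowski's inequality:
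\begin{equation*}
 \Big(\int_{|u|\leq1}\|F_{M_{A^2u}v}\|_p^p\td u\Big)^{2/p}\ll A^{2\eps}\sum_\Box\Big(\int|W(u)|^p\|F_{M_{A^2u}v_\Box}\|_p^p\td u\Big)^{2/p}.
\end{equation*}
For $|u|\leq A$, Lemma~\ref{lem:Modulation} and $\calS(\sigma-\frac18,e')$ bound the norm on the right by $O(\ell^{e'}\|v_\Box\|_{k,\ell})$. For $|u|>A$ the trivial bound $O(r^{d/2}\|v_\Box\|_{0,\ell})$ suffices, because $W$ decays rapidly. So the right hand side is $O(\ell^{2e'+2\eps}\|v\|_{k,\ell}^2)$. Together with \eqref{eq:Insert} this proves \eqref{eq:Step}.

Starting from the trivial bound, finitely many applications of \eqref{eq:Step} show that $\calS(\sigma-\frac18,e')$ implies $\calS(\sigma,e'+\eps)$ for every $\eps>0$. Since $\calS(1,\frac d2)$ holds, the proposition follows by induction.\qed

\subsection{Proof of Theorem~\ref{thm:B}~(1)}

Choose $\sigma\geq\max(2,d/\eps)$ and put $\ell=L^{1/\sigma}\leq L^{1/2}$. For $V$ supported in a fixed compact set we have $\|V_L\|_{k,\ell}\ll\|V\|_{C^k}$. Proposition~\ref{prop:Lp} then gives
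\begin{equation*}
 \|F_{V_L}\|_p\ll L^\eps\|V\|_{C^k}.
\end{equation*}
To insert the supremum, expand the elements of $\calA$ in Fourier series on a large box and multiply by a fixed cutoff function. This writes each $V\in\calA$ as $\sum_{m\in\ZZ^n}c_m(V)V^{(m)}$. The profiles $V^{(m)}$ do not depend on $V$ and satisfy $\|V^{(m)}\|_{C^k}\ll(1+|m|)^k$, while $\sup_{V\in\calA}|c_m(V)|$ decays rapidly. The triangle inequality finishes the proof.\qed

\section{Incidence geometry - equidistribution of tubes}\label{sec:Incidence}

It remains to prove Theorem~\ref{thm:B}~(2). We interpolate between a bound for a high moment of $\mu$ and an asymptotic formula for its second moment. Let $R\geq2$ and $0<\eta_1,\eta_2\leq1$, and recall that $N=\eta_1\eta_2R^d$.

\begin{proposition}\label{prop:Moment}
Let $s=\max(2,d-1)$. If $N\geq1$, then $\|\mu\|_{L^s(X)}\ll R^\eps$ for every $\eps>0$.
\end{proposition}

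\begin{proposition}\label{prop:Variance}
There is $\delta>0$ such that
\begin{equation*}
 \big\|\mu-\vol(X)^{-1}\big\|_{L^2(X)}^2\ll\eta_1+\eta_2\log R+N^{-1}+R^{-\delta}.
\end{equation*}
\end{proposition}

\subsection{Small simplices in separated sets}

Call non-zero vectors $v_1,\ldots,v_k\in\RR^d$ \emph{$\kappa$-transversal} if $|v_1\wedge\cdots\wedge v_k|\geq\kappa|v_1|\cdots|v_k|$. Call $(w_0,\ldots,w_k)$ a \emph{$\kappa$-simplex} if the vectors $w_i-w_0$, $1\leq i\leq k$, are $\kappa$-transversal. Single points count as $\kappa$-simplices.

\begin{lemma}\label{lem:Simplices}
For $s>1$ and $\eps>0$ there is $\kappa>0$ such that every $1$-separated set $S\subseteq[-R,R]^d$ satisfies
\begin{equation*}
 |S|^s\ll R^\eps\sum_{k=0}^d\ \sum_{(w_0,\ldots,w_k)}\ \prod_{i=1}^k\Big(\frac{R}{|w_i-w_0|}\Big)^{s-1},
\end{equation*}
where the inner sum runs over the $\kappa$-simplices in $S$.
\end{lemma}

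\begin{proof}
Let $A$ be a large integer. Partition $[-R,R]^d$ repeatedly, each cube into $A^d$ children, so that the cubes of level $l$ have side $r_l=2RA^{-l}$. Stop at a level $l_*\leq\log R/\log A+O(1)$ at which each cube contains at most one point of $S$. For $w\in S$ and $l<l_*$, let $n_l(w)$ be the number of children meeting $S$ of the cube of level $l$ containing $w$. Put $\Pi(w)=\prod_ln_l(w)$.

Assume that $S$ is not empty. If we descend the tree by choosing at each step a random child meeting $S$, we arrive at $w$ with probability $\Pi(w)^{-1}$. Hence $\sum_w\Pi(w)^{-1}=1$, and H\"older's inequality gives
\begin{equation}
 |S|^s\leq\sum_{w\in S}\Pi(w)^{s-1}.\label{eq:Tree}
\end{equation}

We attach a simplex to each $w_0\in S$. Start with $w_0$ alone, and go through the levels $l=l_*-1,\ldots,0$. As long as the cube of level $l$ containing $w_0$ has a point of $S$ at distance at least $r_{l+1}$ from the affine span of the points already chosen, append such a point. Let $(w_0,\ldots,w_k)$ be the result, and let $l_i$ be the level at which $w_i$ was appended. Then $|w_i-w_0|\leq\sqrt d\,r_{l_i}$, so this is a $\kappa$-simplex with $\kappa=(A\sqrt d)^{-d}$.

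When level $l$ is finished, all points of $S$ in the current cube lie within $r_{l+1}$ of a flat of dimension $k_l=\#\{i\geq1:l_i\geq l\}$. Therefore $n_l(w_0)\leq C_dA^{k_l}$ with $C_d$ depending only on $d$, and
\begin{equation*}
 \Pi(w_0)\leq C_d^{l_*}\prod_{i=1}^kA^{l_i+1}\ll_AC_d^{l_*}\prod_{i=1}^k\frac{R}{|w_i-w_0|}.
\end{equation*}
Insert this in \eqref{eq:Tree}, and take $A$ so large that $C_d^{(s-1)l_*}\ll R^\eps$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Moment}}

Let $S(g)=\{\gamma\in\Gamma:\gamma g\in U\}$, so that $\mu(g)\ll N^{-1}|S(g)|$. The tube $U$ is covered by $O(N)$ right translates of the tube in which $\eta_2$ is replaced by $\eta_2/N$. By the triangle inequality it is enough to show that $\int_X|S(g)|^s\td g\ll R^\eps$ when $N=1$.

By Lemma~\ref{lem:Separation}, a fixed positive proportion of the elements $\gamma g$, $\gamma\in S(g)$, have $1$-separated $\xi$-coordinates. It follows that
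\begin{equation}
 |S(g)|^s\ll R^\eps\sum_{k=0}^d\ \sum_{\gamma_0,\ldots,\gamma_k\in S(g)}\ \prod_{i=1}^k\Big(\frac{R}{|w_i-w_0|}\Big)^{d-2},\label{eq:Tuples}
\end{equation}
where $w_i$ is the $\xi$-coordinate of $\gamma_ig$, and the sum is restricted to $\kappa$-simplices with $|w_i-w_0|\geq1$ for $i\geq1$. For $d\geq3$ this is Lemma~\ref{lem:Simplices}, as $s-1=d-2$. For $d=2$ we have $s=2$, and the terms with $k\leq1$ already count all pairs in the separated set.

Integrate \eqref{eq:Tuples} over $X$ and unfold the sum over $\gamma_0$. We may then take $\gamma_0=1$ and integrate over $g=ha_t\nb_\xi\in U$. Write $u_i=u_{\gamma_i}$, and restrict to dyadic ranges $\varrho_i\leq\varrho_{\gamma_i}<2\varrho_i$. By \eqref{eq:Cocycle} and Lemma~\ref{lem:Local}~(1), a tuple contributes only if $\zeta\in E_{\gamma_i}$ and
\begin{equation*}
 |w_i-w_0|\asymp|\nabla u_i(\zeta)|\asymp\varrho_i\ll R
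\end{equation*}
for all $i\geq1$, the vectors $\nabla u_i(\zeta)$ are $\kappa$-transversal, and
\begin{equation}
 |u_i(\zeta)|\leq2\eta_1,\qquad|Oe_1\cdot\nabla u_i(\zeta)|\ll\eta_2R.\label{eq:Conditions}
\end{equation}
These conditions involve only $\zeta$ and $O$. The integration over $t$ and $\xi$ gives a factor $O(N)=O(1)$.

Cover $\BB_0$ by $O(R^d)$ balls of radius $c/R$, where $c$ is small in terms of $\kappa$. For each ball $B$ we have three estimates.
\begin{itemize}
\item By Lemma~\ref{lem:Local}~(2), only $O(\prod_i\varrho_i^d)$ tuples contribute at some point of $B$.
\item Fix such a tuple. The gradients of the functions $u_i/\varrho_i$ have length $\asymp1$ and are $\kappa$-transversal at one point of $B$. By Lemma~\ref{lem:Local}~(1) they vary by $O(c)$ on $B$. Together with $d-k$ linear functions, the $u_i/\varrho_i$ thus form a bi-Lipschitz chart of $B$. So the first conditions in \eqref{eq:Conditions} hold on a proportion $O(\prod_i\eta_1R/\varrho_i)$ of $B$.
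\item Fix also $\zeta$. The vector $Oe_1$ is uniformly distributed on the sphere. By transversality, the slabs in \eqref{eq:Conditions} cut out a subset of the unit ball of volume $O(\prod_i\eta_2R/\varrho_i)$. This subset contains the segment from $0$ to each admissible $Oe_1$, so the same bound holds for the measure of the admissible $O$.
\end{itemize}
With the weights in \eqref{eq:Tuples}, each choice of dyadic ranges therefore contributes
\begin{equation*}
 \ll R^\eps\prod_{i=1}^k\varrho_i^d\cdot\frac{\eta_1R}{\varrho_i}\cdot\frac{\eta_2R}{\varrho_i}\cdot\Big(\frac{R}{\varrho_i}\Big)^{d-2}=R^\eps N^k=R^\eps.
\end{equation*}
There are $O((\log R)^d)$ such choices.\qed

\subsection{Proof of Proposition~\ref{prop:Variance}}

We first show that the second moment hardly depends on $\eta_1$ and $\eta_2$. It can then be evaluated on a thick tube, where mixing applies.

\begin{lemma}\label{lem:Pairs}
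There is a number $Z(R)$, independent of $\eta_1$ and $\eta_2$, such that
\begin{equation*}
 \int_X\mu^2\td g=Z(R)+O\big(\eta_1+\eta_2\log R+N^{-1}\big).
\end{equation*}
\end{lemma}

\begin{proof}
By unfolding, $\int_X\mu^2=\sum_\gamma\int_G\Theta(g)\Theta(\gamma g)\td g$. Use \eqref{eq:Cocycle}, put $t=e^\sigma$, and integrate over $\xi$ and $O$. Up to a fixed constant factor, the term of $\gamma$ becomes
\begin{equation*}
 \iint f_0(\zeta)f_0(\gamma\zeta)\,e^{d(\sigma-u_\gamma)}\vartheta_{\eta_1}(\sigma)\vartheta_{\eta_1}(\sigma-u_\gamma)\,\Lambda\big(e^\sigma P|\nabla u_\gamma|\big)\frac{\td\sigma\td\zeta}{P^d},
\end{equation*}
where $\Lambda(r)$ is the mean of $\Xi*\Xi$ over the sphere of radius $r$. We have
\begin{equation}
 \Lambda(r)=r^{-1}R^{1-d}\Lambda_0(r/R)+O\big(\eta_2R^{2-d}r^{-2}\big)\label{eq:Lambda}
\end{equation}
for a fixed smooth function $\Lambda_0$ of bounded support on $[0,\infty)$. Indeed, for $r\geq10\eta_2R$ the factor $\vartheta_{\eta_2R}*\vartheta_{\eta_2R}$ of $\Xi*\Xi$ confines the direction to within $O(\eta_2R/r)$ of the equator, and replacing this factor by a Dirac mass gives \eqref{eq:Lambda}. For $r<10\eta_2R$, both $\Lambda(r)$ and the main term are dominated by the error term.

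The finitely many $\gamma$ with $\varrho_\gamma$ below a large constant contribute $O(N^{-1})$. For the others, Lemma~\ref{lem:Local}~(1) gives $|\nabla u_\gamma|\asymp\varrho_\gamma$ within distance $4c/\varrho_\gamma$ of $E_\gamma$, if $c$ is small. Only those with $\varrho_\gamma\ll R$ contribute.

Consider a dyadic range $\varrho\leq\varrho_\gamma<2\varrho$. Insert a smooth partition of unity in $\zeta$, subordinate to $O(\varrho^d)$ balls $B$ of radius $c/\varrho$. By Lemma~\ref{lem:Local}~(2) there are $O(\varrho^{2d})$ pairs $(B,\gamma)$ for which $B$ meets $E_\gamma$. For each of them, $u=u_\gamma$ and $d-1$ linear functions of $\varrho\zeta$ form a chart of $B$. As a function of $\varrho\zeta$, this chart and its inverse have uniformly bounded derivatives. Integrating out the linear coordinates, we see that the main term in \eqref{eq:Lambda} contributes
\begin{equation*}
 \iint D(u,\sigma)\,e^{d(\sigma-u)}\vartheta_{\eta_1}(\sigma)\vartheta_{\eta_1}(\sigma-u)\td u\td\sigma.
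\end{equation*}
Here $D$ does not depend on $\eta_1$ or $\eta_2$. For $|\sigma|\leq1$, its size and its Lipschitz constant are $O(\varrho^{-d-1}R^{1-d})$. So this integral is $D(0,0)+O(\eta_1\varrho^{-d-1}R^{1-d})$. In the same way, the error term in \eqref{eq:Lambda} contributes $O(\eta_2\varrho^{-d-2}R^{2-d})$.

Let $Z(R)$ be the sum of all the numbers $D(0,0)$. The errors in one dyadic range add up to $O(\eta_1(\varrho/R)^{d-1}+\eta_2(\varrho/R)^{d-2})$. Since $d\geq2$, summing over $\varrho\ll R$ proves the lemma.
\end{proof}

We use the decay of matrix coefficients in the following standard form (see e.g.\ \cite[Theorem 1.12 and Section 3]{KM99}).

\begin{fact}\label{fct:Mixing}
There are $0<\kappa_0<1$ and an $L^2$-Sobolev norm $\|\cdot\|_{\mathrm{Sob}}$ on $X$ such that every smooth $\Phi$ which is orthogonal to the locally constant functions satisfies
\begin{equation*}
 \Big|\int_X\Phi(g\nb_\xi)\overline{\Phi(g)}\td g\Big|\ll(1+|\xi|)^{-\kappa_0}\|\Phi\|_{\mathrm{Sob}}^2.
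\end{equation*}
\end{fact}

To evaluate $Z(R)$, take for the moment $\eta_1=\eta_2=\eta=R^{-\delta_1}$ with $\delta_1>0$ small. Let $\mu_1$ be defined like $\mu$, but with $\Xi$ replaced by $\Xi_1(\xi)=\prod_i\vartheta(\xi_i)$. Its Sobolev norm is $O(\eta^{-k})$ for a fixed $k$. If $X$ has two components, then $\mu_1$ gives them equal mass, because $O$ is uniformly distributed in $O(d)$. So Fact~\ref{fct:Mixing} applies to $\mu_1-\vol(X)^{-1}$. For the average $\mu^\sharp(g)=\int\mu_1(g\nb_{-\xi})\Xi(\xi)\td\xi$ it gives
\begin{equation*}
 \big\|\mu^\sharp-\vol(X)^{-1}\big\|_2^2\ll\eta^{-2k}\int(1+|\xi|)^{-\kappa_0}(\Xi*\Xi)(\xi)\td\xi\ll\eta^{-2k}R^{-\kappa_0}.
\end{equation*}
On the other hand, $\mu^\sharp$ is the density built from $\Xi*\Xi_1$, so
\begin{equation*}
 \|\mu-\mu^\sharp\|_1\leq\|\Xi-\Xi*\Xi_1\|_{L^1(\RR^d)}\ll(\eta R)^{-1}.
\end{equation*}
Lemma~\ref{lem:Separation} shows that $\mu\ll R^d/N=\eta^{-2}$. For $\delta_1$ small enough we conclude that
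\begin{equation*}
 \int_X\mu^2\td g-\vol(X)^{-1}=\big\|\mu-\vol(X)^{-1}\big\|_2^2\ll\eta^{-2}\big\|\mu-\vol(X)^{-1}\big\|_1\ll R^{-\delta_1}.
\end{equation*}
Lemma~\ref{lem:Pairs} now gives $Z(R)=\vol(X)^{-1}+O(R^{-\delta_1}\log R)$. Applying Lemma~\ref{lem:Pairs} once more, with arbitrary $\eta_1$ and $\eta_2$, proves Proposition~\ref{prop:Variance}.\qed

\subsection{Proof of Theorem~\ref{thm:B}~(2)}

Under the hypotheses of the theorem, Proposition~\ref{prop:Variance} gives $\|\mu-\vol(X)^{-1}\|_2\ll R^{-\delta}$ for some $\delta>0$. If $n\leq4$ this suffices, since $\frac n2\leq2$ and $X$ has finite volume. If $n\geq5$ then $2<\frac n2<d-1$, and the claim follows by H\"older's inequality from this estimate and Proposition~\ref{prop:Moment}.\qed

\appendix

\section{Formulas for special functions}

\subsection{Bessel functions}

The functions $\sqrt sK_\nu(s)$ and $\sqrt sI_\nu(s)$ solve $f''=(1+(\nu^2-\frac14)s^{-2})f$. As $s\to\infty$ we have (see \cite[8.451]{GR07})
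\begin{equation}
 \sqrt{2s/\pi}\,K_\nu(s)=e^{-s}\big(1+O(s^{-1})\big),\qquad\sqrt{2\pi s}\,I_\nu(s)=e^{s}\big(1+O(s^{-1})\big),\label{eq:BesselAsymptotics}
\end{equation}
and these relations may be differentiated. The constant $J$ of the introduction equals $\int_0^\infty K_\nu(s)^2s^{d-1}\td s$ (see \cite[6.576~(4)]{GR07}).

\subsection{Spherical functions}

A spherical function is the integral over the boundary of a product of two powers of the Poisson kernel (see \cite[Chapter IV, Lemma 4.4]{Hel84}). In the Klein model of $\Sigma$, with $\td\omega$ of mass one, this reads
\begin{equation}
 \varphi'_t(q,\tilde q)=\int_{S^{d-1}}\calP(q,\omega)^{\rho'-it}\calP(\tilde q,\omega)^{\rho'+it}\td\omega,\qquad\calP(q,\omega)=\frac{\sqrt{1-|q|^2}}{1-q\cdot\omega}.\label{eq:SphericalKlein}
\end{equation}
In the half-space model of $\HH^n$ the corresponding integral is a convolution on $\RR^d$. The Fourier transform of $(1+|x|^2)^{-d/2\mp\nu}$ is a multiple of $|\xi|^{\pm\nu}K_\nu(|\xi|)$ (cf.\ \cite[Lemma 3.5]{MO}). Hence the spherical function $\varphi_\nu$ of $\HH^n$ with eigenvalue $\frac{d^2}{4}-\nu^2$ is
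\begin{equation}
 \varphi_\nu(z,\tilde z)=\frac{(y\tilde y)^{d/2}}{J\vol(S^{d-1})}\int_{\RR^d}K_\nu(|\xi|y)K_\nu(|\xi|\tilde y)e^{i\xi\cdot(x-\tilde x)}\td\xi.\label{eq:SphericalBessel}
\end{equation}
The constant is determined by $\varphi_\nu(z,z)=1$.

\end{document}
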